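\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\rad}{\mathrm{rad}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Absence of Dulmage--Mendelsohn percolation for maximum matchings of the diluted square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delete each site of $\Z^2$ independently with probability $\delta$, and consider the maximum matchings of what remains in a large box. The edges used by at least one of them split the graph into its Dulmage--Mendelsohn regions. Simulations of Bhola, Biswas, Islam and Damle suggest that the regions carrying unmatched vertices stay finite for every $\delta>0$, and that their size diverges like a power of $1/\delta$. We prove the first prediction, with exponential tails, and disprove the second: the size is $\exp(\Theta(\delta^{-2/3}))$. In particular, any density of vacancies makes dimer correlations decay exponentially. The proof exploits fluctuations in the number of ``hi-mode'' sites in a family of adaptively placed sets.
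\end{abstract}

\section{Introduction}

\subsection{Background}

We study maximum matchings of site percolation on $\Z^2$. Fix $\delta\in(0,1/2]$ and declare each site vacant with probability $\delta$ and occupied otherwise, independently. For finite $V\subset\Z^2$, let $G_V$ be the nearest-neighbor graph on the occupied sites of $V$. A matching is a set of disjoint edges (dimers), and the vertices it misses are monomers. Keep only the edges of $G_V$ that lie in some matching of maximum size. The connected components of the resulting graph are the \emph{regions} of $G_V$. This decomposition goes back to Dulmage and Mendelsohn \cite{DM}.

Choosing a maximum matching of $G_V$ amounts to choosing one in each region. So monomers cannot leave their regions, and a uniform maximum matching is independent from one region to another. The basic question is: do the regions stay bounded as $V$ grows? Without vacancies, a square of even side is a single region, and dimer correlations decay only polynomially \cite{FS}.

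Bhola, Biswas, Islam and Damle \cite{BBID} showed that the regions carrying monomers support the topologically protected zero-energy states of a particle hopping on $G_V$. They named the long-range connectivity of these regions Dulmage--Mendelsohn percolation. Their simulations find a percolating phase in three dimensions. In two dimensions they find none for $\delta>0$, and they fit the growth of the regions as $\delta\to0$ by a power $\delta^{-\nu}$ with $\nu$ near $5$. We know of no earlier rigorous result on either planar prediction in the range where the occupied sites percolate.

By K\"onig's theorem the problem is dual to a hard-core model at zero temperature, in which vacancies act as a random field. The closest rigorous work therefore concerns the Imry--Ma phenomenon, established by Aizenman--Wehr \cite{AW} and recently extended to the hard-core model by Ayuso Ventura--Chiarini--Helmuth--Powell \cite{ACHP}. For the planar Ising model in a Gaussian field of strength $\epsilon$, Aizenman--Peled \cite{AP} proved polynomial decay of the boundary influence. Ding--Xia \cite{DX} and Aizenman--Harel--Peled \cite{AHP} proved exponential decay, and Bar-Nir \cite{BN} bounded the decay length by $\exp(\exp(C\epsilon^{-2}))$. Ding--Wirth \cite{DW} showed that at zero temperature the influence begins to drop at the length $\exp(\Theta(\epsilon^{-4/3}))$, and asked whether this length also governs the rate. These quantitative proofs rely on the field being Gaussian. Our disorder takes two values, and the regions are determined by the ties between ground states, which do not occur for a continuous field.

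Our main tool comes from the work of Damron, Hanson, Houdr\'e and Xu \cite{DHHX} on first-passage percolation. They condition on the number of hi-mode (large) weights in a set and, following \cite{AGKW}, use a fair coin to place this number in the lower or upper half of its distribution. Turning the coin over changes uniformly placed weights, and the effects add up over many scales. We let the coins also decide where the next sets are placed.

\subsection{Main results}

Write $\La_n=[-n,n]^2\cap\Z^2$. Let $\rad_V$ be the largest value of $\|v\|_\infty$ over the sites $v$ of the regions that meet $\La_1$, or $0$ if there are none.

\begin{thm}\label{thm:upper}
There is $C<\infty$ such that for all $\delta\in(0,1/2]$, all $n\ge1$ and all finite $V\supset\La_n$,
\[
\PP(\rad_V>n)\le 2\exp\bigl(-n\,e^{-C\delta^{-2/3}}\bigr).
\]
\end{thm}

\begin{rem}
Let $e$ be an edge at the origin and $e'$ an edge outside $\La_n$. Given $G_V$, the events that a uniform maximum matching uses $e$ and $e'$ are independent unless $\rad_V>n$. So the same bound holds for the expected absolute value of their covariance.
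\end{rem}

The second result shows that the exponent $2/3$ is sharp.

\begin{thm}\label{thm:lower}
There are $c,\delta_0>0$ such that the following holds for $\delta\le\delta_0$, $1\le n\le\exp(c\delta^{-2/3})$ and all finite $V\supset\La_{n+1}$. With probability at least $\delta/2$, a region carrying a monomer meets both $\La_1$ and $\La_n^c$.
\end{thm}

\begin{rem}
Together, the theorems give $c'\delta^{-2/3}\le\log\EE\,\rad_{\La_N}\le C'\delta^{-2/3}$ for small $\delta$ and all large $N$. So no power law holds as $\delta\to0$. A length $\xi=\exp(A\delta^{-2/3})$ has slope $\frac23\log\xi$ on a log-log plot against $1/\delta$. This is about $5$ when $\xi$ is a few thousand, which may explain the fit in \cite{BBID}.
\end{rem}

We prove Theorem~\ref{thm:upper} in Section~\ref{sec:upper} and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. The constants $c,C>0$ never depend on $\delta$, and $|\cdot|$ is the Euclidean norm. Paths take nearest-neighbor steps, while $*$-paths may also step diagonally. A path cannot cross a $*$-path without sharing a site with it.

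\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Give a site $v$ the charge $q_v=1$ if it is occupied and even, $q_v=-1$ if it is occupied and odd, and $q_v=0$ if it is vacant. Put $q(S)=\sum_{v\in S}q_v$.

\begin{defin}
A site is hi-mode if its charge takes the larger of its two possible values. We write $b_v$ for the indicator that $v$ is hi-mode.
\end{defin}

A set $S$ of vertices of $G_V$ is \emph{closed} if it contains all neighbors in $G_V$ of its even vertices. It is \emph{optimal} if it maximizes $q(S)$ among closed sets. Unions and intersections of optimal sets are optimal. The following fact is classical.

\begin{lem}\label{lem:konig}
An edge of $G_V$ lies in some maximum matching if and only if no optimal set contains exactly one of its ends. In particular, optimal sets are unions of regions.
\end{lem}

\begin{proof}
Let $I(S)$ consist of the even vertices in $S$ and the odd vertices outside $S$. This is a bijection from closed sets to independent sets, and $\#I(S)-q(S)$ is constant. So the complements of the $I(S)$, for $S$ optimal, are the minimum vertex covers. The set $S$ separates the ends of an edge exactly when the cover contains both.

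By K\"onig's theorem, the size $m$ of a minimum cover equals that of a maximum matching. So the cover contains just one end of each edge of the matching. Conversely, if $uv$ is in no maximum matching, then $G_V-u-v$ has a cover of size at most $m-2$. Adding $u$ and $v$ to it gives a minimum cover of $G_V$.
\end{proof}

We next introduce boundary conditions. For finite $\La$ and $\zeta\subset\La^c$, call $S\subset\Z^2$ \emph{admissible} if $S\setminus\La=\zeta$ and no lattice edge meeting $\La$ has its even end in $S$ and its odd end outside $S$. Such sets exist, since we may add to $\zeta$ the odd sites of $\La$. Let $F_\La^\zeta$ be the maximum of $q(S\cap\La)$ over admissible $S$, and let $S^\zeta_\La$ be the smallest maximizer. We write $+$ for $\zeta=\La^c$ and $-$ for $\zeta=\emptyset$, and set
\[
D_\La=S^+_\La\setminus S^-_\La,\qquad \Gamma_\La=F^+_\La-F^-_\La,\qquad D_n=D_{\La_n}.
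\]
The disagreement set $D_\La$ contains $\La^c$ and depends only on the charges in $\La$.

\begin{lem}\label{lem:basic}
Let $U\subset\La$.
\begin{enumerate}
\item $S^\zeta_\La$ is increasing in $\zeta$ and $q$. Also $S^-_U\subset S^\zeta_\La\subset S^+_U$, so $D_\La\subset D_U$. If the outer vertex boundary of $U$ lies in $D_\La$, then $D_\La\cap U=D_U\cap U$. Every site of $D_\La$ is joined to $\La^c$ by a path in $D_\La$.
\item Let $q'$ be obtained from $q$ by raising the charge at $v\in\La$ by one. Then $S^\zeta_\La(q')$ is also a maximizer for $q$, and $\Gamma_\La(q')-\Gamma_\La(q)=\mathbf 1\{v\in D_\La(q')\}$.
\item Let $q=q'$ on $\La\setminus U$. If $Z\subset\La\setminus U$ meets every path in $D_{\La\setminus U}$ from $U$ to $\La^c$, then $|\Gamma_\La(q)-\Gamma_\La(q')|\le2\#Z$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $S,S'$ be maximizers for $(\zeta,q)\le(\zeta',q')$. Counting charges in $\La$, we have
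\[
q(S\cap S')+q'(S\cup S')\ge q(S)+q'(S'),
\]
so $S\cap S'$ is a maximizer for $(\zeta,q)$. This gives the existence and monotonicity of the smallest maximizer. Moreover $S^\zeta_\La=S_U^{\zeta'}$ for $\zeta'=S^\zeta_\La\setminus U$, and inside $U$ this depends on $\zeta'$ only through the outer vertex boundary of $U$. The other claims follow. For the last one, take $U$ to be a component of $D_\La$ contained in $\La$.

2. The difference $F^\zeta_\La(q')-F^\zeta_\La(q)$ is $0$ or $1$, and it is $0$ exactly when some maximizer for $q'$ omits $v$. So it equals $\mathbf 1\{v\in S^\zeta_\La(q')\}$, which gives both claims.

3. Let $W\subset\La$ be the set reached from $U$ by paths in $D_{\La\setminus U}\setminus Z$. By item 1, $S^+_\La(q)$ and $S^-_\La(q')$ agree on the outer vertex boundary of $W$, except possibly on $Z$. Exchange the two sets on $W$. Then remove the even sites of $Z$ from both and add the odd sites of $Z$ to both. The resulting sets are admissible, so
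\[
F^+_\La(q')+F^-_\La(q)\ge F^+_\La(q)+F^-_\La(q')-2\#Z.
\]
The same holds with $q$ and $q'$ interchanged.
\end{proof}

\subsection{Outline of the proof}

Most of the work is to show that $D_n$ rarely reaches the origin. As in \cite{AP}, we compare two quantities. Changing the number of hi-mode sites moves $\Gamma$ in proportion to the density $\mu$ of the disagreement set. On the other hand, the change in $\Gamma$ is limited by the cost $\tau$, per unit length, of cutting that set. As in \cite{DX,AHP}, if disagreement paths are $t$ times longer than straight lines, then $\tau\le C\mu/t$.

In step 1 we study holes in the disagreement set. A scale at which holes are likely increases $t$ by a fixed factor. This is the mechanism of Aizenman--Burchard \cite{AB}. Over a stretch of scales at which holes are unlikely, $\tau$ decreases much faster than $\mu$, because a cut can be steered through the holes.

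In step 2 we apply the hi-mode argument on $k$ scales at once and obtain $\sqrt\delta\,\mu k^{3/4}\le C\tau$. In step 3 we deduce that a scale with likely holes appears within about $(t\sqrt\delta)^{-4/3}$ scales. These waiting times form a geometric series, with sum of order $\delta^{-2/3}$.

Step 4 returns to the regions. Those with an excess of even sites and those with an excess of odd sites cannot cross each other, so by symmetry they are at most critical. We use ties between maximizers to show that they are strictly subcritical.

\subsection{Step 1. Cuts, tortuosity and holes.}

A \emph{scale} is a power of $2$ that is at least $8$. In steps 1--3 we translate only by even vectors, which preserves all laws. A site is \emph{shielded in $\La$ by $Z$} if no path in $D_\La\setminus Z$ joins it to $\La^c$. It remains shielded when $Z$ or $\La$ is enlarged.

\begin{defin}
Let $\ell$ be a scale.
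\begin{enumerate}
\item $M(\ell)$ is the number of even sites in $D_{8\ell}\cap\La_{4\ell}$.
\item $Q(\ell)$ is the least number such that any $x,y\in\La_{2\ell}$ with $|x-y|\le\ell$ are joined by a $*$-path in $\La_{4\ell}$ that is shielded in $\La_{8\ell}$ by some $Z\subset\La_{8\ell}$ with $\#Z\le Q(\ell)\ell$. Put $f(\ell,\tau)=\PP(Q(\ell)>\tau)$.
\item The box $\La_{8\ell}$ is $t$-tortuous if every path in $D_{8\ell}$ that starts in $\La_{2\ell}$ and ends at distance at least $\ell$ from its start has at least $t\ell$ steps. Let $g(\ell,t)$ be the probability that this fails.
\item A hole at scale $\ell$ is a $*$-path that crosses the annulus $\La_{8\ell}\setminus\La_{4\ell}$ and avoids $D_{16\ell}$. Let $p(\ell)$ be the probability that one exists, and let $p[\ell,L]$ be the sum of $p$ over the scales in $[\ell,L]$.
\end{enumerate}
\end{defin}

Always $Q\le2$ and $g(\ell,1)=0$. If $\La_{8\ell}$ is $t$-tortuous, then $D_{8\ell}$ contains at most $2M(\ell)/(t\ell)$ disjoint paths from $\La_{2\ell}$ to the boundary of $\La_{4\ell}$. By Menger's theorem, that many sites shield all of $\La_{2\ell}$. Thus
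\begin{equation}\label{eq:menger}
Q(\ell)\le 2M(\ell)/(t\ell^2)\quad\text{if $\La_{8\ell}$ is $t$-tortuous.}
\end{equation}
If there is no hole at scale $\ell$, then $D_{16\ell}$ contains a circuit around the annulus. Item 1 of Lemma~\ref{lem:basic}, applied to the interior of this circuit, gives
\begin{equation}\label{eq:nohole}
D_{16\ell}\cap\La_{4\ell}=D_{8\ell}\cap\La_{4\ell}\quad\text{if there is no hole at scale $\ell$.}
\end{equation}

We call the translates of $\La_{8\ell}$ by points of $\ell\Z^2$ the \emph{$\ell$-blocks}. Each has its own $Q$ and its own tortuosity, and disjoint blocks are independent. Take a curve of length $s$ between two sites. Divide it into pieces of length at most $\ell-2$, round the division points to sites, and link consecutive ones using the nearest block. We call the resulting $*$-path a \emph{chain}. Its blocks lie within distance $13\ell$ of the curve. If they all have $Q\le\tau$, then in any $\La$ containing them the chain is shielded by at most
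\begin{equation}\label{eq:chain}
\tau\bigl((1+4/\ell)s+\ell\bigr)
\end{equation}
sites. Suppose that a closed chain separates $U$ from $\La^c$ and that its blocks lie in $\La\setminus U$. Then its shielding set can serve as $Z$ in item 3 of Lemma~\ref{lem:basic}.

Similarly, take a path in $D_\La$ from $x$ to $y$, and cut it each time it has moved a distance at least $\ell$ from the previous cut. If the blocks nearest to its sites lie in $\La$ and are $t$-tortuous, then its number of steps is at least
\begin{equation}\label{eq:length}
t\bigl((1-1/\ell)|x-y|-\ell\bigr).
\end{equation}

The first lemma carries bounds on $f$ and $g$ to all larger scales.

\begin{lem}\label{lem:persist}
There are $C_0$ and a scale $R_0\ge\max(2C_0,2^{10})$ such that for all scales $\ell\ge R\ge R_0$, integers $i\ge1$ and scales $L\ge R^{i^2}\ell$,
\begin{align*}
f(\ell,\tau)\le R^{-11}&\ \Longrightarrow\ f(L,(1+C_0/R)\tau)\le R^{-2^i},\\
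g(\ell,t)\le R^{-11}&\ \Longrightarrow\ g(L,(1-C_0/R)t)\le R^{-2^i}.
\end{align*}
\end{lem}

\begin{proof}
Let $K$ be a large scale. Call an $\ell$-block centered in $\La_{4K\ell}$ bad if it has $Q>\tau$. Outside an event of probability $CK^4f(\ell,\tau)^2$, no two bad blocks are disjoint. Their centers then lie in $z+\La_{16\ell}$ for some $z\in\ell\Z^2$.

Join $x,y\in\La_{2K\ell}$ by the chain along the segment $xy$. If it uses a bad block, add the closed chain along the boundary of $z+\La_{32\ell}$. This costs at most $C\tau\ell$ sites and shields all of $z+\La_{20\ell}$, so the links in bad blocks cost nothing. Hence
\[
f\bigl(K\ell,(1+C/K+C/\ell)\tau\bigr)\le CK^4f(\ell,\tau)^2 .
\]
For $g$, call a block bad if it is not $t$-tortuous. Stop the path when it has moved a distance $K\ell$, and discard the part between its first and last visits to $z+\La_{20\ell}$. Applying \eqref{eq:length} to what remains gives the same inequality with the factor $1-C/K-C/\ell$.

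Now put $K_j=2^jR$. Write $L/\ell$ as a product of $J$ powers of two, the $j$-th lying in $[K_j,2K_j^2]$ for $0\le j<J$. To do so, take $K_0,K_1,\dots$ for as long as possible and absorb the remainder into the last factor. Then $J\ge i$. Apply the one-step bound to each factor in turn. The relative losses are at most $C/K_j$ and sum to $O(1/R)$. The successive failure probabilities satisfy $f_{j+1}\le K_j^9f_j^2$, so $y_j=K_j^{10}f_j$ satisfies $y_{j+1}\le y_j^2$. Since $y_0\le1/R$, the claim follows.
\end{proof}

Holes improve both bounds.

\begin{lem}\label{lem:holes}
Let $R$ be a sufficiently large scale and let $\ell\ge R^5$.
\begin{enumerate}
\item If $p(\ell)\ge R^{-7/5}$ and $f(\ell/R,\tau)\le R^{-32}$, then $f(L,(1-\frac1{2R})\tau)\le R^{-32}$ for all scales $L\ge R^{33}\ell$.
\item If $p(\ell)\ge R^{-1/2}$ and $g(\ell/R^2,t)\le R^{-40}$, then $g(L,(1+\frac1{30R^2})t)\le R^{-40}$ for all scales $L\ge R^{49}\ell$.
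\end{enumerate}
\end{lem}

\begin{proof}
The ends of a hole are at least $4\ell-1$ apart, and the model is invariant under rotation by $\pi/2$. So for each unit vector $e$, with probability at least $p(\ell)/2$ there is a hole whose ends $u,w$ satisfy $(w-u)\cdot e\ge2\ell$.

1. Except with probability $CR^{-28}$, all $(\ell/R)$-blocks centered in $\La_{4R\ell}$ have $Q\le\tau$. Consider points $x',y'\in\ell\Z^2\cap\La_{2R\ell}$ at least $R\ell/3$ apart, and let $e$ be the direction of $y'-x'$. The rectangle of half-width $\sqrt R\,\ell/8$ around the middle third of $x'y'$ contains $cR^{3/2}$ disjoint translates of $\La_{16\ell}$. Except with probability $CR^4\exp(-cR^{1/10})$, for every such pair one of these translates contains a hole as above.

Now let $x,y\in\La_{2R\ell}$ with $|x-y|\le R\ell$. If $|x-y|\le R\ell/2$, use the straight chain of $(\ell/R)$-blocks. Otherwise round $x,y$ to $x',y'$ and take the corresponding hole. The vectors $u-x$ and $y-w$ have components at least $R\ell/8$ along $e$ and at most $\sqrt R\,\ell/4$ across it. Therefore
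\[
|u-x|+|y-w|\le R\ell-2\ell+\ell/2 .
\]
Use chains from $x$ to $u$ and from $w$ to $y$. The hole itself is shielded at no cost. By \eqref{eq:chain}, in both cases the total cost is at most $\tau(R-1)\ell$. Thus $f(R\ell,(1-1/R)\tau)\le R^{-22}$. Apply Lemma~\ref{lem:persist} with $R^2$ in place of $R$ and $i=4$.

2. Except with probability $CR^{-34}$, all $(\ell/R^2)$-blocks centered in $\La_{4R\ell}$ are $t$-tortuous. Split the range of $u\cdot e$ into $23$ intervals of length $\ell$. This gives a number $s$ such that, with probability at least $p(\ell)/46$, some hole has $u\cdot e\le s-\ell/2$ and $w\cdot e\ge s+\ell/2$.

Consider $x',y'\in(\ell/16)\Z^2\cap\La_{4R\ell}$ at least $R\ell/2$ apart, and take $e$ normal to $x'y'$. Along the middle third of $x'y'$ we can place $cR$ disjoint translates of $\La_{16\ell}$, offset according to $s$. Each contains, with probability at least $p(\ell)/46$, a hole crossing the strip of half-width $\ell/3$ around the line $x'y'$. Except with probability $CR^4\exp(-c\sqrt R)$, every pair has such a hole.

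Take a path in $D_{8R\ell}$ from $x\in\La_{2R\ell}$, stopped at the first $y$ with $|x-y|\ge R\ell$. Round $x,y$ to $x',y'$, moving each by less than $\ell/20$. The path avoids the hole, so it visits a site $z$ at distance at least $\ell/4$ from the line $x'y'$. Hence
\[
|x-z|+|z-y|\ge\ell\sqrt{R^2-(0.1)^2+(0.4)^2}\ge R\ell+\ell/(15R).
\]
Applying \eqref{eq:length} to both parts gives $g(R\ell,(1+\frac1{20R^2})t)\le R^{-33}$. Apply Lemma~\ref{lem:persist} with $R^3$ and $i=4$.
\end{proof}

We measure cost and density by quantiles. Put $a=R_0^{-11}$ and $\eta=a/32$, and define
\[
\tau(\ell)=\min\{\tau\ge0:f(\ell,\tau)\le a\},\qquad
\mu(\ell)=\max\{\mu:\PP(M(\ell)\ge\mu\ell^2)\ge a/2\}.
\]
Then
\begin{equation}\label{eq:taumu}
\tau(\ell)\le2\mu(\ell)/t\ \text{ if } g(\ell,t)\le a/2,\qquad
\tau(\ell)\ge1/\ell\ \text{ if } p(4\ell)\le1/2 .
\end{equation}
The first bound follows from \eqref{eq:menger}. For the second, note that $\ell\tau(\ell)$ is an integer and that $Q(\ell)=0$ forces $D_{8\ell}\cap\La_{2\ell}=\emptyset$. Four translates of this event produce a hole at scale $4\ell$. So $\tau(\ell)=0$ would give $p(4\ell)\ge1-4a$.

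Fix scales $\ell<L$. Call an even site $z\in\La_{2L}$ \emph{rich} if the translate of $M(\ell)$ to $z$ is at least $\mu(\ell)\ell^2$. Call it \emph{intact} if there is no hole around $z$ at any scale in $[\ell,L]$. By \eqref{eq:nohole} and the inclusion $\La_{8L}\subset z+\La_{16L}$,
\begin{equation}\label{eq:rich}
z\text{ rich and intact}\ \Longrightarrow\ z+\La_{4\ell}\text{ contains at least $\mu(\ell)\ell^2$ even sites of }D_{8L}.
\end{equation}

\begin{lem}\label{lem:window}
Let $c_1=a/512$. There is $p_*\in(0,\eta/2)$ with the following property. Suppose that $\ell\ge R_0$, that $\eta/2\le p[\ell,L]\le\eta$, and that $p\le p_*$ at all scales in $[\ell,L]$. Then
\[
\PP\bigl(M(L)\ge c_1\mu(\ell)L^2\bigr)\ge1/2\qquad\text{and}\qquad \tau(L)\le c_1\tau(\ell)/2 .
\]
In particular, $\mu(L)\ge c_1\mu(\ell)$.
\end{lem}

\begin{proof}
If $p_*$ is small, then $L/\ell$ is large. The $J\ge(L/\ell)^2/64$ points of $32\ell\Z^2\cap\La_{2L}$ are rich independently. So with probability at least $3/4$, at least $aJ/4$ of them are rich. By Markov's inequality, with probability at least $3/4$, at most $4\eta J=aJ/8$ fail to be intact. The first claim now follows from \eqref{eq:rich}.

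For the second, assign to each scale in $[\ell,L]$ with $p>0$ the least power of two $R$ such that $R^{-7/5}\le p$. Then $R\ge p_*^{-5/7}$. Some $R$ is assigned to at least $R^{6/5}$ scales, because otherwise
\[
p[\ell,L]\le\sum_R R^{6/5}(R/2)^{-7/5}\le Cp_*^{1/7}<\eta/2 .
\]
Among these scales choose $cR^{6/5}/\log R$ that differ from each other, and from $\ell$ and $L$, by factors of at least $R^{34}$. Since $R$ is large, Lemma~\ref{lem:persist}, used with $R_0$, gives $f(\ell',2\tau(\ell))\le R^{-32}$ for all $\ell'\ge R^{33}\ell$. Apply item 1 of Lemma~\ref{lem:holes} at each chosen scale in turn. We get
\[
\tau(L)\le2\tau(\ell)\exp(-cR^{1/5}/\log R),
\]
which suffices if $p_*$ is small.
\end{proof}

\subsection{Step 2. Changing the number of hi-mode sites.}

Let $E$ be a set of $m$ even sites, let $\nu$ be the law of $(b_v)_{v\in E}$, and let $N$ be the number of hi-mode sites in $E$. As in \cite{DHHX}, we sample $N$ by applying its quantile function to a uniform variable on $[0,1]$, and then choose a uniform $N$-element subset of $E$. Let $\nu^+$ and $\nu^-$ be the laws obtained when the uniform variable is conditioned to lie above and below $1/2$. Then $\nu=(\nu^++\nu^-)/2$. Let $\mathcal T_E$ be the event $(N-\EE N)^2\le8m\delta/a$, which fails with probability at most $a/8$.

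\begin{lem}\label{lem:count}
Let $E\subset\La$, fix the charges outside $E$, and put $Y=\#(E\cap D_\La)$. Then
\begin{equation}\label{eq:sperner}
\nu(Y)\le C\sqrt{m/\delta}\,(\max\Gamma_\La-\min\Gamma_\La).
\end{equation}
If $m\delta$ exceeds a large constant, then also
\begin{equation}\label{eq:gain}
\nu^+(\Gamma_\La)-\nu(\Gamma_\La)\ge c\sqrt{\delta/m}\;\nu(Y\mathbf 1_{\mathcal T_E}).
\end{equation}
\end{lem}

\begin{proof}
Put $d_j=\nu(\Gamma_\La\mid N=j)-\nu(\Gamma_\La\mid N=j-1)$. Removing a uniform element from a uniform $j$-set leaves a uniform $(j-1)$-set. A vacant even site of $\La$ is in no smallest maximizer, so all sites counted by $Y$ are hi-mode. Item 2 of Lemma~\ref{lem:basic} therefore gives $d_j=\nu(Y\mid N=j)/j\ge0$. Since $\nu(N=j)\le C/\sqrt{m\delta}$,
\[
\nu(Y\mathbf 1_{\{N=j\}})\le C\sqrt{m/\delta}\;d_j .
\]
Summing over $j$ proves \eqref{eq:sperner}. Next,
\[
\nu^+(\Gamma_\La)-\nu(\Gamma_\La)=\sum_jd_j\min\{\nu(N\ge j),\nu(N<j)\}.
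\]
By the Berry--Esseen theorem, the minimum is at least $c$ for the values of $j$ allowed by $\mathcal T_E$. This proves \eqref{eq:gain}.
\end{proof}

We first use the lemma at a single scale. Let $Y(\ell)$ be the number of even sites in $D_{32\ell}\cap\La_{4\ell}$. Let $T(\ell)$ be the sum of $Q$ over the $128$ $\ell$-blocks centered on the boundary of $\La_{16\ell}$. These blocks lie in $\La_{32\ell}\setminus\La_{4\ell}$. Linking their consecutive centers gives a closed $*$-path around $\La_{4\ell}$ that is shielded by at most $\ell T(\ell)$ sites. Item 3 of Lemma~\ref{lem:basic} and \eqref{eq:sperner} give
\begin{equation}\label{eq:onescale}
\EE\bigl[Y(\ell)\bigm|(q_v)_{v\notin\La_{4\ell}}\bigr]\le C\delta^{-1/2}\ell^2\,T(\ell).
\end{equation}

From now on put $\kappa=c_0\sqrt\delta$. The constant $c_0\in(0,1)$ is chosen after all the other constants of steps 1--3, so we may assume that $\kappa$ is small. The next proposition uses many scales. The idea of growing a polygon adaptively, and the resulting exponent $3/4$, come from \cite{DW}; the exponent goes back to Leighton--Shor \cite{LS}.

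\begin{prop}\label{prop:plant}
Let $\kappa^{-1}\le\ell\le2^{\kappa^{-2}}$ and $L=2^k\ell$ with $k\ge\kappa^{-1/2}$. If $p[\ell,L]\le\eta$, then
\[
\kappa\,\mu(\ell)\,k^{3/4}\le C\tau(\ell).
\]
\end{prop}

\begin{proof}
Put $\ell'=2^{\lfloor k/4\rfloor}\ell$. By Lemma~\ref{lem:persist}, $f(\ell',2\tau(\ell))\le1/\ell$. With \eqref{eq:taumu}, this gives
\begin{equation}\label{eq:meanQ}
\EE Q(\ell')\le4\tau(\ell).
\end{equation}

\emph{The polygon.} Let $n=\lfloor k/8\rfloor$, $\theta=n^{-1/2}$ and $w_j=8^{-j}L$. For $0\le j<n$, divide $[0,L]$ into $8^j$ intervals of length $w_j$, said to be of level $j$. Give every interval $I$ an independent fair sign $\sigma_I$. Put $\varphi_0=0$ and
\[
\varphi_{j+1}(x)=\varphi_j(x)+\sigma_I\,\theta\,\mathrm{dist}(x,I^c)\qquad\text{for $x\in I$, $I$ of level $j$.}
\]
The derivatives of these tent functions are orthogonal, so $\int(\varphi_n')^2=n\theta^2L=L$. Hence the polygon $P=\{0\le x\le L,\ -L\le y\le\varphi_n(x)\}$ has perimeter at most $5L$.

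The \emph{core} of an interval $I$ of level $j$ is the parallelogram
\[
\{(x,y):x\text{ in the middle half of }I,\ |y-\varphi_j(x)|\le\theta w_j/16\}.
\]
It depends only on the signs of lower levels. Above the middle half of $I$, its tent has height at least $\theta w_j/4$. All later tents together have height at most $\theta w_j/14$, and later cores have half-height at most $\theta w_j/128$. So the core is at vertical distance at least $\theta w_j/10$ from the graph of $\varphi_n$ and from all later cores. Thus the cores are disjoint, and the core of $I$ is inside $P$ if $\sigma_I=+$ and outside $P$ if $\sigma_I=-$.

All slopes are at most $\sqrt n$, and $\theta w_j\ge n^{-1/2}2^{3k/8}\ell'$. Therefore every core is at distance more than $100\ell'$ from the boundary of $P$. A core of level $j$ contains $m\asymp\theta w_j^2$ even sites and at least $cm/\ell^2$ disjoint translates of $\La_{4\ell}$. Let $A\subset\La_{2L}$ be the set of sites within distance $20\ell'$ of $P$.

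\emph{The charges.} List the intervals in order of level. Let $\sigma_1,\dots,\sigma_J$ be their signs and $E_1,\dots,E_J$ the sets of even sites in their cores. Given the signs, let $\PP_i^\sigma$ be the law under which $E_h$ has law $\nu^{\sigma_h}$ for each $h\ge i$ and all other sites have their original law, independently. Let $\Phi_i$ be the mean of $\Gamma_A$ under $\PP_i^\sigma$, averaged over the signs.

Couple $\PP^\sigma_1$ and $\PP^\sigma_{J+1}$ so that they agree off the cores. The closed chain of $\ell'$-blocks along the boundary of $P$ has at most $CL/\ell'$ links. Its blocks lie in $A$ and avoid the cores, so they have their original law. Item 3 of Lemma~\ref{lem:basic} and \eqref{eq:meanQ} give
\begin{equation}\label{eq:top}
\Phi_1-\Phi_{J+1}\le C\tau(\ell)L .
\end{equation}

Now consider $\Phi_i-\Phi_{i+1}$. If $\sigma_i=-$, then $E_i$ is outside $A$ and there is no contribution. If $\sigma_i=+$, then \eqref{eq:gain} and the inclusion $D_A\supset D_{8L}$ bound the contribution below by the mean under $\PP^\sigma_{i+1}$ of
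\[
c\sqrt{\delta/m}\;\#(E_i\cap D_{8L})\,\mathbf 1_{\mathcal T_{E_i}},\qquad m=\#E_i .
\]
This expression does not involve $\sigma_{i+1},\dots,\sigma_J$. Average over $\sigma_J$, then over $\sigma_{J-1}$, and so on down to $\sigma_{i+1}$. Each core is determined by earlier signs and $\nu=(\nu^++\nu^-)/2$. So this averaging turns $\PP^\sigma_{i+1}$ into the original law $\PP$, with $E_i$ a fixed set.

Under $\PP$, the probability that a given even site is rich and intact and that $\mathcal T_{E_i}$ occurs is at least $a/2-\eta-a/8\ge a/4$. By \eqref{eq:rich}, if $E_i$ has level $j$, then
\[
\Phi_i-\Phi_{i+1}\ge c\mu(\ell)\sqrt{\delta\theta}\,w_j .
\]
The $w_j$ sum to $L$ over the intervals of each level. Hence $\Phi_1-\Phi_{J+1}\ge c\mu(\ell)\sqrt\delta\,n^{3/4}L$. Comparing with \eqref{eq:top} proves the proposition.
\end{proof}

\subsection{Step 3. Decay of the boundary influence.}

\begin{lem}\label{lem:wait}
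Let $t\ge1$ and $\kappa^{-1}\le\ell\le2^{\kappa^{-3/2}}$, and suppose that $g(\ell,t)\le a/2$. Then $p(2^k\ell)>p_*$ for some $0\le k\le C_1(\kappa t)^{-4/3}+\kappa^{-1}$, where $C_1$ is a constant.
\end{lem}

\begin{proof}
Let $k$ be the integer part of this bound, and assume for a contradiction that $p\le p_*$ at all scales in $[\ell,2^k\ell]$. Put $\ell_0=\ell$. Let $\ell_{i+1}$ be the largest scale at most $2^k\ell$ with $p[\ell_i,\ell_{i+1}]\le\eta$, and stop on reaching $2^k\ell$. Lemma~\ref{lem:window} applies to every window $[\ell_i,\ell_{i+1}]$ except possibly the last. By \eqref{eq:taumu}, $\mu(\ell_0)>0$, and the ratios $r_i=\tau(\ell_i)/\mu(\ell_i)$ at the starts of the windows satisfy
\[
r_0\le2/t,\qquad r_{i+1}\le r_i/2 .
\]

Take a window other than the last and put $L=\ell_{i+1}$. By \eqref{eq:nohole}, $Y(L)=M(L)$ except with probability $2p_*$. Also $T(L)\le128\tau(L)$ except with probability $128a$. So by Lemma~\ref{lem:window}, with probability at least $1/4$ we have both
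\[
Y(L)\ge c_1\mu(\ell_i)L^2\qquad\text{and}\qquad T(L)\le128\tau(\ell_i).
\]
Integrating \eqref{eq:onescale} over the second event gives $r_i\ge c\kappa$. Therefore there are at most $C\log(1/\kappa)$ windows.

By Proposition~\ref{prop:plant}, every window, including the last, has
\[
\log_2(\ell_{i+1}/\ell_i)\le\kappa^{-1/2}+C(r_i/\kappa)^{4/3}.
\]
Summing gives $k\le C(\kappa t)^{-4/3}+C\kappa^{-1/2}\log(1/\kappa)$. This is false if $C_1$ is large and $\kappa$ is small.
\end{proof}

\begin{prop}\label{prop:decay}
There is $C_2$ such that, with $\xi=\exp(C_2\delta^{-2/3})$,
\[
\PP(v\in D_{v+\La_r})\le2e^{-r/\xi}\qquad\text{for all sites $v$ and all }r\ge1 .
\]
\end{prop}

\begin{proof}
Fix a large scale $R\ge p_*^{-2}$. Say that $t$ \emph{holds from} $\ell$ if $g(L,t)\le R^{-40}$ for all scales $L\ge\ell$. The value $t=1$ holds from the first scale above $1/\kappa$.

If $t$ holds from $\ell$, apply Lemma~\ref{lem:wait} at $R^2\ell$ and then item 2 of Lemma~\ref{lem:holes}. We find that $(1+\frac1{30R^2})t$ holds from a scale $\ell'$ with
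\[
\log_2(\ell'/\ell)\le C_1(\kappa t)^{-4/3}+\kappa^{-1}+C .
\]
After $C\log(1/\kappa)$ repetitions, $2\kappa^{-2}$ holds from a scale $\ell_*$ with $\log_2\ell_*\le C\kappa^{-4/3}$. This bound also shows that all the scales used are in the range of Lemma~\ref{lem:wait}. By Lemma~\ref{lem:persist}, $g(\ell,\kappa^{-2})\le\ell^{-5}$ for all scales $\ell\ge\ell_1:=\ell_*^2$.

Put $m(r)=\PP(0\in D_r)$. By monotonicity, $\EE Y(\ell)\ge c\ell^2m(64\ell)$ and $\EE M(\ell)\le C\ell^2m(\ell)$. So \eqref{eq:onescale} and \eqref{eq:menger} give, for $\ell\ge\ell_1$,
\[
m(64\ell)\le C\kappa^{-1}\bigl(\kappa^2m(\ell)+\ell^{-5}\bigr)\le\tfrac12\,64^{-3}\bigl(m(\ell)+\ell^{-3}\bigr).
\]
By induction, $m(\ell)\le(\ell_1/\ell)^3$ for $\ell=64^j\ell_1$. Choose such an $\ell$ in $[\ell_1^4,64\ell_1^4)$. Then $\PP(M(\ell)>0)\le C/\ell_1$, which is as small as we like.

If $v\in D_{v+\La_r}$ and $r\ge C\ell$, a path in this set joins $v$ to the outside of $v+\La_r$. Following it gives a self-avoiding $*$-path in $\ell\Z^2$ of length at least $cr/\ell$, starting next to $v$, whose blocks all have $M>0$. A fixed fraction of these blocks are disjoint. A union bound over the $*$-paths gives a probability at most $Ce^{-cr/\ell}$. Since $\log\ell\le C\kappa^{-4/3}$, the proposition follows.
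\end{proof}

\subsection{Step 4. Using the ties.}

A hat will denote an object defined with the roles of even and odd sites exchanged, so that $\hat q=-q$. The complements of the maximizers with boundary condition $+$ are the hatted maximizers with boundary condition $-$. Hence
\begin{equation}\label{eq:disjoint}
\text{every maximizer in $\La$ with boundary condition $+$ is disjoint from }\hat S^-_\La .
\end{equation}
Let $K\ge4$ be a large integer, to be chosen below. Let $r$ be the least even integer above $\xi^2$, and put $L=r^K$. By increasing $C_2$, we may assume that $r\ge1/\delta$ and that $r$ is large in terms of $K$. Define
\[
S^r=\{v:v\in S^+_{v+\La_r}\},\qquad \hat S^r=\{v:v\in\hat S^+_{v+\La_r}\}.
\]

The odd sites, joined along the diagonals of unit squares, form a rotated copy of $\Z^2$. Its planar dual is formed in the same way by the even sites. Call an odd diagonal open in $\omega$ if both its ends and at least one other corner of its square lie in $S^r$. Define $\hat\omega$ on the even diagonals in the same way from $\hat S^r$. The process $\omega$ has the symmetries of its lattice and has range of dependence $O(r)$. It is increasing in $(b_v)$, and so positively associated by Harris' inequality. Up to a shift, $\hat\omega$ has the same law.

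We will show that $\hat\omega$ blocks $\omega$ even after $\omega$ is given extra hi-mode sites. The argument is in the spirit of \cite{AG,LSS}. Let $\PP_t$ be the product law with $\PP_t(b_v=0)=(1-t)\PP(b_v=0)$. Put $k=\#\La_{2r}$ and $s=\delta/(4k)$.

\begin{lem}\label{lem:sprinkle}
For $0\le t\le s/2$ there is a coupling of $b\sim\PP$ and $b^t\sim\PP_t$ with the following property. With probability at least $1-1/L$, no open edge of $\omega(b^t)$ in $\La_{10L}$ crosses an open edge of $\hat\omega(b)$.
\end{lem}

\begin{proof}
Scan $\La_{20L}$ in a fixed order. Independently of $b$, put each site $v$ into a set $X$ with probability $s$, unless $v+\La_{2r}$ already contains a point of $X$. Let $b'=\max(b,\mathbf 1_X)$.

Condition on the values of $b'$ before $v$, and let $u$ be an earlier site. Removing $u$ from a possible value of $X$ multiplies its prior probability by at least $(1-s)^k/s\ge1/(2s)$. It multiplies the likelihood of the observed values by at least $\delta$. So $u\in X$ has conditional probability at most $2s/\delta=1/(2k)$. Thus $v$ is available with conditional probability at least $1/2$, and $b'_v=0$ has conditional probability at most $(1-s/2)\PP(b_v=0)$. We can therefore couple so that $b^t\le b'$ on $\La_{20L}$.

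Suppose that $v\in\La_{11L}$ lies in both $S^r(b')$ and $\hat S^r(b)$. The box $B=v+\La_r$ contains at most one point of $X$. By item 2 of Lemma~\ref{lem:basic}, $S^+_B(b')$ is a maximizer for $b$. By \eqref{eq:disjoint}, $v\notin\hat S^-_B(b)$, so $v\in\hat D_B(b)$. By Proposition~\ref{prop:decay}, such a $v$ exists with probability at most $CL^2e^{-r/\xi}\le1/L$. If none exists, then the two diagonals of a square cannot both be open.
\end{proof}

Let $\mathcal C(m,n)$ be the event that $\omega$ crosses $[-m,m]\times[-n,n]$ from left to right, in the coordinates of its own lattice. We use two known results.
\begin{enumerate}
\item (K\"ohler-Schindler--Tassion \cite[Theorem 1]{KT}.) There is an increasing homeomorphism $\psi$ of $[0,1]$ such that every positively associated bond percolation that is invariant under the symmetries of $\Z^2$ satisfies $\PP(\mathcal C(3n,n))\ge\psi(\PP(\mathcal C(n,3n)))$ for all $n\ge1$.
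\item (O'Donnell--Saks--Schramm--Servedio \cite{OSSS}.) Suppose that an event $\mathcal A$ depending on finitely many independent bits is decided by a randomized algorithm that reads each bit with probability at most $\rho$. Then $\PP(\mathcal A)\PP(\mathcal A^c)\le\rho\sum_v\PP(v\text{ is pivotal for }\mathcal A)$.
\end{enumerate}
Fix a small constant $\epsilon_0>0$, as needed for the last union bound of this section.

\begin{prop}\label{prop:small}
If $K$ is large enough, then $\PP(\mathcal C(n_0,3n_0))<\epsilon_0$ for some $n_0\in[10r,L]$.
\end{prop}

\begin{proof}
Assume not, and put $\epsilon_1=\psi(\epsilon_0)$. Then for all $n\in[10r,L]$, each of $\omega$ and $\hat\omega$ crosses a $6n\times2n$ rectangle the long way with probability at least $\epsilon_1$. Let $\mathcal A=\mathcal C(L,L)$. A top-to-bottom crossing by $\hat\omega$ of a central $L\times3L$ rectangle blocks $\mathcal A$. So Lemma~\ref{lem:sprinkle} gives
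\[
\epsilon_1\le\PP_t(\mathcal A)\le1-\epsilon_1/2\qquad\text{for }0\le t\le s/2 .
\]

By positive association, $\hat\omega$ has a circuit in a square annulus of radii $n$ and $3n$ with probability at least $\epsilon_1^4$. These events are independent for $n=10r,100r,\dots$, and $r\le L^{1/4}$. Apply Lemma~\ref{lem:sprinkle} again. Under $\PP_t$, an open path joins the $3r$-neighborhood of a given site of $\La_{5L}$ to distance $\sqrt L$ with probability at most $CL^{-c}$. Here $c$ does not depend on $K$.

To decide $\mathcal A$, choose a uniform vertical line of the square and explore the open clusters that meet it. A bit $b_v$ is read only if the line passes within distance $2\sqrt L$ of $v$, or if a path as above starts near $v$. So $\rho\le CL^{-c}$. By Russo's formula,
\[
\frac{d}{dt}\PP_t(\mathcal A)\ge\delta\sum_v\PP_t(v\text{ is pivotal})\ge c\,\delta L^{c}.
\]
Integrating over $[0,s/2]$ gives $1\ge c\,\delta^2r^{-2}L^{c}\ge c\,r^{cK-4}$. This is false for large $K$.
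\end{proof}

We can now finish the proof of Theorem~\ref{thm:upper}. Suppose that a region $H$ meets both $\La_1$ and $\La_n^c$, and fix an optimal set $S$. By Lemma~\ref{lem:konig}, $H$ lies in $S$ or in its complement. The complement is optimal for the hatted problem, so at the cost of a factor $2$ we consider only the first case.

Add to $S$ all odd sites that are not vertices of $G_V$, and let $\zeta$ be the part of the resulting set outside $\La_n$. The vertices of $G_V$ in $S^\zeta_{\La_n}$ form a closed set whose charge is at least $q(S)$, and hence an optimal set. It contains $H\setminus\La_n$, so it contains all of $H$. Thus $H\subset S^+_{\La_n}$.

Inside $\La_{n-r}$, the set $S^+_{\La_n}$ is contained in $S^r$, and it contains all four neighbors of each of its even sites. So $\omega$ has an open path from $\La_2$ to the outside of $\La_{n-r-3}$. An open crossing of an annulus of radii $n_0$ and $3n_0$ has probability less than $4\epsilon_0$, and annuli whose centers are $Cn_0$ apart are independent. If $\epsilon_0$ is small, the union bound that ended the proof of Proposition~\ref{prop:decay} gives $\PP(\rad_V>n)\le Ce^{-cn/n_0}$. Since $n_0\le r^K\le\exp(C\delta^{-2/3})$, the theorem follows. \qed

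\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

A \emph{domain} is a connected component, in $G_V$, of an optimal set or of its complement. Let $\mathcal E$ be the event that $0$ is occupied and lies in no domain contained in $\La_n$. We will show that $\PP(\mathcal E)\ge1/2$. The argument combines Dobrushin's shift for the hard-core model \cite{Do} with the idea of Ding--Zhuang \cite{DZ} of transforming the disorder together with the configuration.

\bigskip\noindent
{\bf Step 1. Shifting a small domain.} Let $w$ be the field of occupation variables, and let $w'$ be an independent copy. Write $\alpha(w)$ for the independence number of $G_V$. It changes by at most one when one variable is changed. For a finite set $A$ and a coordinate vector $e$, put
\[
w^A_v=\begin{cases}
w_v&\text{if }v\notin A,\\
w_{v-e}&\text{if }v\in A,\ v-e\in A,\\
w'_v&\text{if }v\in A,\ v-e\notin A,
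\end{cases}
\qquad X_A=\alpha(w^A)-\alpha(w).
\]
Each $w^A$ has the same law as $w$. Let $\partial A$ be the edge boundary of $A$. Let $y_A$ be the number of endpoints of edges of $\partial A$ that are vacant in $w$ or in $w'$.

Suppose that $0$ lies in a domain contained in $\La_n$, arising from the optimal set $S$. Let $A$ be the domain together with the finite components of its complement. Then $A$ and $A^c$ are connected, so $\partial A$ is dual to a circuit. Let $I=I(S)$ be the maximum independent set from the proof of Lemma~\ref{lem:konig}. An edge of $\partial A$ either has a vacant outer end or has neither end in $I$. So by deleting at most $4y$ sites from $I$, where $y$ is the number of vacant outer ends, we get a set $I_0$ that touches no edge of $\partial A$.

Choose $e$ so that $B=\{v\in A:v-e\notin A\}$ has at least $\#\partial A/4$ sites. The set
\[
(I_0\setminus A)\cup\bigl((I_0\cap A)+e\bigr)
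\]
is independent and is occupied in $w^A$. None of its sites lies in $B$ or is adjacent to $B$, because $I_0$ avoids the ends of $\partial A$. So we may add to it those sites of the larger parity class of $B$ that are occupied in $w'$. This gives
\begin{equation}\label{eq:shift}
X_A\ge\#\partial A/8-4y_A .
\end{equation}

\bigskip\noindent
{\bf Step 2. No shift gains this much.} Fix $e$. We show that with probability $1-o(1)$ as $\delta\to0$, \eqref{eq:shift} fails for every connected $A$ with connected complement and $0\in A\subset\La_n$. With probability $1-O(\delta^{1/3})$, neither $w$ nor $w'$ has a vacancy within distance $2\delta^{-1/3}$ of $0$. In that case $X_A=y_A=0$ whenever $\#\partial A\le\delta^{-1/3}$.

For larger sets we use two known results. Let $(\gamma_v)$ be independent standard Gaussian variables, and put $\gamma(A)=\sum_{v\in A}\gamma_v$.
\begin{enumerate}
\item For $N\ge2$ we have $\EE\max_{\emptyset\ne A\subset\La_N}|\gamma(A)|/\#\partial A\le C(\log N)^{3/4}$. For simply connected sets this follows from \cite[Proposition 2.2]{DW}, which is based on \cite{LS,T}. The general case follows by splitting a set into components and holes.
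\item Let $\mathcal F$ be a finite family of finite sets containing $\emptyset$. Let $(Z_A)_{A\in\mathcal F}$ satisfy $Z_\emptyset=0$ and
\[
\PP\bigl(|Z_A-Z_{A'}|>\sqrt{u\delta\,\#(A\triangle A')}+u\bigr)\le2e^{-u}\qquad\text{for all }u>0 .
\]
Then for $u\ge1$, with probability at least $1-e^{-u}$,
\[
\max_{\mathcal F}|Z_A|\le C\Bigl(\sqrt\delta\,\EE\max_{\mathcal F}\gamma(A)+\log\#\mathcal F+\sqrt{u\delta\max_{\mathcal F}\#A}+u\Bigr).
\]
This is the chaining bound \cite[Theorem 3.5]{Di} combined with Talagrand's majorizing measure theorem \cite{T}.
\end{enumerate}

The hypothesis of item 2 holds for a constant multiple of $X_A$. Indeed, $w^A$ and $w^{A'}$ use the same variables outside a set of $m\le2\#(A\triangle A')$ sites. Given these variables, $\alpha(w^A)$ and $\alpha(w^{A'})$ have the same law. Each is a function of $m$ independent bits, with martingale increments bounded by $1$ and of conditional variance at most $\delta$. Bernstein's inequality for martingales gives the required tail.

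Consider the sets $A$ with $\lambda\le\#\partial A<2\lambda$, where $\delta^{-1/3}\le\lambda\le Cn^2$. There are at most $C^\lambda$ of them. Tile $\Z^2$ by squares of side $h=\lceil\delta^{-1/4}\rceil$, and let $A^\circ$ be the union of the tiles contained in $A$. The circuit around $A$ meets a connected family of at most $C\lambda/h$ tiles. Hence $\#(A\setminus A^\circ)\le Ch\lambda$ and $\#\partial A^\circ\le C\lambda$, and $A^\circ\subset\La_{2\lambda}$ takes at most $e^{C\lambda/h}$ values. Items 1 and 2, with $u=h$, show that with probability at least $1-e^{-h}$,
\[
\max|X_{A^\circ}|\le C\bigl(\sqrt\delta\,\lambda(\log\lambda)^{3/4}+\lambda/h+\sqrt{h\delta}\,\lambda+h\bigr)\le\lambda/100 .
\]
The last inequality holds if the constants $c$ and $\delta_0$ in the theorem are small.

Next, $|X_A-X_{A^\circ}|$ and $y_A$ are each bounded by a sum of two binomial variables of mean at most $Ch\lambda\delta$, which count vacancies. So they exceed $\lambda/100$ with probability at most $C(Ch\delta)^{\lambda/200}$. For small $\delta$ this survives the union bound over the $C^\lambda$ sets $A$. When all three bounds hold, \eqref{eq:shift} fails. It suffices to consider $O(\delta^{-2/3})$ values of $\lambda$, so the total error probability tends to $0$. Taking both choices of $e$, we conclude that $\PP(\mathcal E)\ge1/2$ for small $\delta$.

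\bigskip\noindent
{\bf Step 3. From domains to regions.} A component of the smallest optimal set is a region by Lemma~\ref{lem:konig}, since no optimal set separates two of its vertices. Its charge is positive, since otherwise it could be removed. So it carries a monomer. By symmetry, the same is true of a component of the complement of the largest optimal set.

Suppose that $\mathcal E$ occurs. If $0$ lies in the smallest optimal set, then its component there is a domain, and so leaves $\La_n$. It is a region as required by the theorem.

Otherwise some optimal set omits $0$. As $0$ is even, the optimal sets of $G_V-0$ are then exactly the optimal sets of $G_V$ that omit $0$. Let $S$ be the largest of them. The domain of $0$ in the complement of $S$ leaves $\La_n$. So in $G_V-0$, some component of the complement of $S$ joins a neighbor of $0$ to $\La_n^c$. Thus making $0$ vacant produces a region as required. This change is injective and multiplies probabilities by $\delta/(1-\delta)\ge\delta$.

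The origin is occupied in the configurations from the first case and vacant in those from the second. So the event in the theorem has probability at least $\delta\,\PP(\mathcal E)\ge\delta/2$. \qed

\end{document}
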